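\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\newcommand{\td}{{\rm td}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Transitivity degrees of locally compact and Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Tits, a $\sigma$-compact locally compact group has no continuous $4$-transitive action on a compact connected space. We show that no bound of this kind survives if either connectedness or local compactness is dropped, even when highly transitive actions are set aside. For every $k$, we construct an amenable, topologically simple, locally compact group whose only non-trivial compact homogeneous space is a Cantor set, on which it acts $k$-transitively but not $(k+1)$-transitively. We also construct a Polish group acting with the same degree of transitivity on the infinite-dimensional torus. Finally, we observe that the bound on multiple transitivity given by the classification of finite simple groups does not extend to locally finite groups.
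\end{abstract}

\tableofcontents

\section{Introduction}

Let a group $G$ act on a set $X$ with at least $k$ elements, and let $X^{(k)}$ be the set of $k$-tuples of distinct points of $X$. The action is called \emph{$k$-transitive} if $X^{(k)}$ is a single orbit, and \emph{highly transitive} if this is so for all $k$. We say that the action has \emph{degree of transitivity $k$} if it is $k$-transitive but not $(k+1)$-transitive. Hull and Osin \cite{HO} studied the \emph{transitivity degree} $\td(G)$, that is, the supremum of those $k$ for which $G$ has a faithful $k$-transitive action. They proved that this invariant is either very small or infinite in many classes of infinite groups, and asked whether the intermediate values occur.

Such a gap is familiar from two classical settings. By the classification of finite simple groups, a finite $6$-transitive permutation group contains the alternating group (see \cite{DM}). By Tits' classification \cite{Tits}, a $\sigma$-compact locally compact group that acts faithfully, continuously, and $2$-transitively on a compact space which is not totally disconnected is a Lie group, and the action is never $4$-transitive. A complete proof of the latter result was given by Kramer \cite[Theorem A and Section 3]{Kra}.

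Less is known about locally compact groups acting on totally disconnected compact spaces. Sharply $k$-transitive actions were studied by Carette and Dreesen \cite{CD}. Without sharpness, the standard examples again suggest a gap. The actions of $PGL_2(\mathbb Q_p)$ on the projective line and of the automorphism group of a regular tree on its boundary have degree of transitivity $3$, while the action of Neretin's group is highly transitive. We know of no earlier example in between. Our first result shows that there is no gap.

\begin{thm}\label{lc}
For every $k\ge 1$, there exists a second countable, totally disconnected, locally compact group $G$ with a faithful continuous action on the Cantor set $X$ such that the following hold.
\begin{enumerate}
\item[(a)] The action is $k$-transitive. There are continuum many orbits on $X^{(k+1)}$, and each of them is dense and meagre.
\item[(b)] $G$ is topologically simple and is an increasing union of compact open subgroups. In particular, $G$ is amenable.
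\item[(c)] Every compact Hausdorff space with more than one point on which $G$ acts continuously and transitively is equivariantly homeomorphic to $X$.
\end{enumerate}
\end{thm}

By part (c), the number $k$ is an invariant of the group. For a topological group $G$, let $\td_c(G)$ be the supremum of those $k$ for which $G$ has a faithful, continuous, $k$-transitive action on a compact Hausdorff space. The analogue of \cite[Question 6.1]{HO} for this invariant has the following answer.

\begin{cor}
Every positive integer is equal to $\td_c(G)$ for some non-discrete, second countable, topologically simple, locally compact group $G$.
\end{cor}

We next keep the space connected and allow the group to be Polish. This is the natural generality for the study of homogeneous continua (compact connected metrizable spaces), whose homeomorphism groups are Polish. Here multiple transitivity is known to have strong consequences. Using Effros' theorem on transitive actions of Polish groups \cite{Eff}, Ungar \cite{Ung} proved that every $2$-homogeneous continuum is locally connected. Kennedy \cite{Ken} proved that if, in addition, some non-trivial homeomorphism fixes a non-empty open set pointwise, then the continuum is $n$-homogeneous for all $n$. Here a space is \emph{$n$-homogeneous} if its homeomorphism group is transitive on $n$-element subsets. Our second result shows that all degrees of transitivity occur in this setting too. Let $\T=\mathbb R/\mathbb Z$.

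\begin{thm}\label{polish}
For every $k\ge 1$, there exists a Polish group with a faithful continuous action on the torus $\T^{\mathbb N}$ that is $k$-transitive but not transitive on $(k+1)$-element subsets.
\end{thm}

It is a long-standing problem, originating in Ungar's work, whether every $2$-homogeneous continuum is $n$-homogeneous for all $n$ (see the section on homogeneity in \cite{Pearl}). Theorem \ref{polish} falls short of solving it, since our group is a proper subgroup of $Homeo(\T^{\mathbb N})$. It does show that a positive answer cannot be obtained by an argument valid for all Polish groups acting on continua.

Finally, we return to countable groups. Their transitivity degrees have been bounded in \cite{LM} and \cite{Ryb} by means of actions on the circle, on trees, and on hyperbolic spaces; the finite values obtained there are at most $3$. One might hope to derive a similar bound for locally finite groups from the classification of finite simple groups. A short argument shows that this is impossible.

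\begin{prop}\label{lf}
For every prime $p\ge 5$, there exists a countably infinite locally finite group $G$ with $\td(G)=p-1$.
\end{prop}

The proofs of the two theorems share one idea. The space is built as a tower of extensions with compact abelian fibres, and at each level we require a certain sum of $k+1$ fibre coordinates to be preserved. One such equation imposes no condition on $k$ of the points, because the remaining point can absorb the error. If the same coordinate were used for all $(k+1)$-tuples, the equations would be too many and $k$-transitivity would be lost. We therefore give each equation its own coordinate. A similar use of $\F_2$-valued coordinates appears in proofs of the extension property for partial automorphisms of finite structures, e.g., in \cite{HKN}. In the connected case the equations can only be satisfied approximately, and the topology of the group is chosen to control the errors.

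In Section 2 we prove Theorem \ref{lc}. Section 3 contains the proof of Theorem \ref{polish}, and Section 4 that of Proposition \ref{lf}. These sections are logically independent. We conclude with some open questions in Section 5.

\section{Locally compact groups acting on the Cantor set}

\paragraph{2.1. The construction.}
Fix $k\ge 1$ and a set $Y_0$ with $k+2$ elements. Suppose that a finite set $Y_n$ has been defined. Let $\Sigma_n$ be the set of its $(k+1)$-element subsets, let $V_n$ be the space of all functions $\Sigma_n\to\F_2$, and put $Y_{n+1}=Y_n\times V_n$. The space
$$
X=Y_0\times V_0\times V_1\times\cdots
$$
is a Cantor set. We denote its projections to $Y_n$ and $V_n$ by $p_n$ and $v_n$, respectively.

Let $\pi\in Sym(Y_n)$ and let $\phi\colon Y_n\times\Sigma_n\to\F_2$ be a function such that
\begin{equation}\label{bal}
\sum_{y\in\sigma}\phi(y,\sigma)=0\quad\text{for all }\sigma\in\Sigma_n.
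\end{equation}
These data define a permutation $(y,v)\mapsto(\pi y,v')$ of $Y_{n+1}$, where
\begin{equation}\label{lift}
v'(\pi\sigma)=v(\sigma)+\phi(y,\sigma).
\end{equation}
We call it a \emph{balanced lift} of $\pi$. Taking $\phi=0$ shows that every $\pi$ has a balanced lift. If we apply the lift given by $(\pi,\phi)$ and then the one given by $(\tau,\psi)$, we obtain the lift of $\tau\pi$ given by the function $\phi(y,\sigma)+\psi(\pi y,\pi\sigma)$, which again satisfies (\ref{bal}). Thus the balanced lifts form a subgroup of the finite group $Sym(Y_{n+1})$.

Let $G_n$ be the group of all homeomorphisms $g$ of $X$ such that, for every $m\ge n$, $g$ induces a permutation $g_m$ of $Y_m$ and $g_{m+1}$ is a balanced lift of $g_m$. Every sequence $(g_m)_{m\ge n}$ of successive balanced lifts defines such a homeomorphism. Hence $G_n$ is a profinite group, it acts continuously on $X$, and the map $G_n\to Sym(Y_n)$ is onto. Let $N_n$ denote the kernel of this map.

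We have $G_n\le G_{n+1}$. Since the identity is a balanced lift of the identity, we also have $N_{n+1}\le N_n$. It follows that the subgroups $N_m$, $m\ge n$, form a base of neighborhoods of $1$ in $G_n$. In particular, $G_n$ is an open topological subgroup of $G_{n+1}$. We define
$$
G=\bigcup_{n\ge 0}G_n
$$
and give $G$ the group topology in which all $G_n$ are open. Then $G$ is second countable, totally disconnected, and locally compact, and its action on $X$ is faithful and continuous.

\paragraph{2.2. Orbits on tuples.}
Let $\bar x=(x_1,\ldots,x_{k+1})\in X^{(k+1)}$. For all sufficiently large $m$, the set $\sigma_m(\bar x)=\{p_m(x_1),\ldots,p_m(x_{k+1})\}$ belongs to $\Sigma_m$. For such $m$ we put
$$
c_m(\bar x)=\sum_{i=1}^{k+1}v_m(x_i)\big(\sigma_m(\bar x)\big)\in\F_2.
$$

\begin{lem}\label{orbits}
The action of $G$ on $X$ is $k$-transitive. Two tuples $\bar x,\bar x'\in X^{(k+1)}$ lie in the same orbit if and only if $c_m(\bar x)=c_m(\bar x')$ for all sufficiently large $m$.
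\end{lem}

\begin{proof}
Let $g\in G$ and $\bar x\in X^{(k+1)}$. Summing (\ref{lift}) over the entries of $\bar x$ with $\sigma=\sigma_m(\bar x)$ and using (\ref{bal}), we obtain $c_m(g\bar x)=c_m(\bar x)$ for all large $m$.

Now let $\bar x,\bar x'\in X^{(r)}$, where $r\in\{k,k+1\}$. Choose $n$ such that $p_n$ is injective on each of the two tuples. If $r=k+1$, assume also that $c_m(\bar x)=c_m(\bar x')$ for all $m\ge n$. We construct successive balanced lifts $g_n,g_{n+1},\ldots$ such that
\begin{equation}\label{match}
g_m(p_m(x_i))=p_m(x_i')\quad\text{for } i=1,\ldots,r.
\end{equation}
Let $g_n$ be any permutation satisfying (\ref{match}). Given $g_m$, put $E=\{p_m(x_1),\ldots,p_m(x_r)\}$ and define $\phi$ on $E\times\Sigma_m$ by
$$
\phi(p_m(x_i),\sigma)=v_m(x_i')(g_m\sigma)-v_m(x_i)(\sigma).
$$
We extend $\phi$ to $Y_m\times\Sigma_m$ separately for each $\sigma$. If $\sigma\not\subseteq E$, we can satisfy (\ref{bal}) by choosing the value at one point of $\sigma\setminus E$. If $\sigma\subseteq E$, then $r=k+1$ and $\sigma=E$, and the sum in (\ref{bal}) equals $c_m(\bar x')-c_m(\bar x)=0$. The balanced lift $g_{m+1}$ given by $(g_m,\phi)$ satisfies (\ref{match}) at level $m+1$. The resulting element of $G_n$ takes $\bar x$ to $\bar x'$.
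\end{proof}

\begin{proof}[Proof of Theorem \ref{lc}(a)]
Start with $k+1$ distinct points of $Y_0$ and choose their coordinates in $V_0,V_1,\ldots$ one after another. In this way we can realize any sequence of zeros and ones as $(c_m(\bar x))_{m\ge 0}$. By Lemma \ref{orbits}, there are continuum many orbits on $X^{(k+1)}$. Each of them is dense since $G_n\to Sym(Y_n)$ is onto for all $n$.

Fix a sequence $(e_m)$ in $\F_2$. Let $Z_n$ be the set of all $\bar x\in X^{(k+1)}$ on which $p_n$ is injective and for which $c_m(\bar x)=e_m$ for all $m\ge n$. This set is closed. Its interior is empty, since for arbitrarily large $m$ we can change $c_m(\bar x)$ by changing only $v_m(x_1)$. Every orbit has the form $\bigcup_nZ_n$ for a suitable sequence $(e_m)$, so it is meagre.
\end{proof}

\paragraph{2.3. Simplicity.}
For a subgroup $H\le G$, let $H_m$ denote the image of $H\cap G_m$ in $Sym(Y_m)$.

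\begin{lem}\label{even}
Let $g\in G$.
\begin{enumerate}
\item[(a)] The permutation $g_m$ is even for all sufficiently large $m$.
\item[(b)] If $H\le G$ is closed and $g_m\in H_m$ for infinitely many $m$, then $g\in H$.
\end{enumerate}
In particular, if $H\le G$ is closed and $Alt(Y_m)\le H_m$ for infinitely many $m$, then $H=G$.
\end{lem}

\begin{proof}
A balanced lift of $\pi\in Sym(Y_n)$ is a composition of affine transformations of the individual fibres $\{y\}\times V_n$ and the map $(y,v)\mapsto(\pi y,v)$. The former are even because $\dim V_n\ge 3$ and the group $AGL_d(\F_2)$ is perfect for $d\ge 3$. The latter is even because $|V_n|$ is even. This proves (a). In (b), the subgroup $H$ meets $gN_m$ for infinitely many $m$, and these cosets form a base of neighborhoods of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lc}(b)]
Only simplicity remains to be checked. Let $H$ be a closed normal subgroup of $G$ containing an element $h\ne 1$. For all large $m$, we have $h\in G_m$, $h_m\ne 1$, and $|Y_m|\ge 5$. Then $H_m$ is a non-trivial normal subgroup of $Sym(Y_m)$ and hence contains $Alt(Y_m)$. By Lemma \ref{even}, $H=G$.
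\end{proof}

\paragraph{2.4. Compact homogeneous spaces.}
We will use the following special case of the classical description of subgroups of small index in symmetric groups.

\begin{lem}[see {\cite[Theorem 5.2B]{DM}}]\label{index}
Let $Y$ be a finite set whose cardinality $N$ is sufficiently large. Suppose that $K\le Sym(Y)$ has index less than $\binom{N}{\lfloor N/4\rfloor}$. Then there is a $K$-invariant subset $\Delta\subseteq Y$ such that $|\Delta|<N/4$ and $Alt(Y\setminus\Delta)\le K$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{lc}(c)]
Let $G$ act continuously and transitively on a compact Hausdorff space $Z$ with more than one point. Let $H$ be the stabilizer of some $z\in Z$. Since $G$ is $\sigma$-compact and locally compact, the orbit map $G/H\to Z$ is a homeomorphism, and the same applies to the action on $X$. Thus it suffices to show that $H$ is the stabilizer of a point of $X$.

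The sets $G_nz$ form an increasing open cover of $Z$, so $G_nz=Z$ for some $n$. For $m>n$, we obtain $G_m=G_n(H\cap G_m)$. Denoting the image of $G_n$ in $Sym(Y_m)$ by $B_m$, we get
\begin{equation}\label{fact}
Sym(Y_m)=B_mH_m.
\end{equation}
Put $a=|Y_{m-1}|$, $b=|V_{m-1}|$, and $N=ab=|Y_m|$. Since $a\ge k+2$, we have $|\Sigma_{m-1}|\ge a$, so $b\ge 2^a$. All elements of $B_m$ are balanced lifts, whence
$$
|Sym(Y_m):H_m|\le|B_m|\le a!\,b^a\le N^a\le N^{\log_2N}.
$$
Therefore Lemma \ref{index} applies to $H_m$ for all large $m$. Let $\Delta_m$ be the subset it provides and let $s=|\Delta_m|$.

By (\ref{fact}), $B_m$ is transitive on $s$-element subsets of $Y_m$. On the other hand, $B_m$ preserves the partition of $Y_m$ into $a$ fibres of size $b$. There is an $s$-element subset meeting some fibre in $\min\{s,b\}$ points, and there is one meeting every fibre in at most $\lceil s/a\rceil$ points. If $2\le s<N/4$, then $\lceil s/a\rceil<\min\{s,b\}$, so these two subsets lie in different orbits. Consequently, $s\le 1$.

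If $\Delta_m=\emptyset$ for infinitely many $m$, then $H=G$ by Lemma \ref{even}, contrary to our assumption on $Z$. Thus $\Delta_m=\{y_m\}$ for all large $m$, and $y_m$ is the only fixed point of $H_m$. The group $H\cap G_m$ fixes $y_{m+1}$, so $H_m$ fixes the projection of $y_{m+1}$ to $Y_m$. Hence this projection is $y_m$. The points $y_m$ therefore determine a point $x\in X$ fixed by $H$.

Conversely, suppose that $g\in G$ fixes $x$. By Lemma \ref{even}(a), we have $g_m\in Alt(Y_m\setminus\{y_m\})\le H_m$ for all large $m$. By Lemma \ref{even}(b), $g\in H$.
\end{proof}

\section{Polish groups acting on the infinite-dimensional torus}

\paragraph{3.1. Outline of the proof.}
Fix $k\ge 1$. We replace the finite sets of Section 2 with finite-dimensional tori $Y_n=Y_{n-1}\times\T^{W_n}$. The group will be obtained by completing a free group on a set $A_1\sqcup A_2\sqcup\ldots$, where each $A_n$ is finite. A suitable generator from $A_n$ takes a $k$-tuple that is close to a target in $Y_{n-1}$ to one that is much closer to the target in $Y_n$. Infinite products of such generators will give $k$-transitivity.

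We can no longer afford a separate coordinate for every $(k+1)$-tuple. Instead, we follow a single tuple $\bar z$ and index the new coordinates by short words $w$ in the earlier generators. The $w$-th coordinate is used for an equation at $w\bar z$. These equations will confine the orbit of $\bar z$ to a meagre set.

There is a risk of circularity here. The generators from $A_{n+1}$ must be very small compared with the distortion of words in $A_n$, and $A_n$ must be large enough to achieve that very accuracy. It is avoided because our Lipschitz bounds do not depend on the number of generators or on the dimensions of the tori. Thus all constants can be fixed in advance.

\paragraph{3.2. The generators.}
Choose positive integers $\ell_1,\ell_2,\ldots$ such that
\begin{equation}\label{ell}
\ell_n\ge 2^n(1+\ell_1+\cdots+\ell_{n-1}),
\end{equation}
and let $L_n=4\ell_n$. Put $K_0=1$ and, for $n\ge 1$, define successively
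$$
M_n=K_{n-1}^{L_n},\qquad
\rho_n=\frac{2^{-n}}{4(k+1)M_n},\qquad
\Lambda_n=\frac{2k+1}{\rho_n},\qquad
K_n=1+2\Lambda_n,
$$
and
\begin{equation}\label{eta}
\eta_n=\frac{2^{-n}}{8(k+1)\Lambda_nL_n^2M_n}.
\end{equation}
Note that the sequence $(K_n)$ is increasing and that $k\eta_n\le\rho_n/2$.

For $t\in\T$, let $|t|$ be the distance from $t$ to $0$. All finite-dimensional tori are equipped with the maximum metric, denoted by $d$. Let $Y_0=\T^2$ and choose points $z_0,\ldots,z_k\in Y_0$ at pairwise distances at least $1/(k+1)$. We regard these as points of all larger tori by setting the additional coordinates equal to $0$.

We now construct tori $Y_n$ and finite sets $A_n$ by induction. Elements of $A_n$ and their formal inverses are called \emph{letters of level $n$}. Suppose that the free group on $A_1\sqcup\ldots\sqcup A_{n-1}$ acts on $Y_{n-1}$ and that every letter acts as a $K_{n-1}$-bi-Lipschitz homeomorphism. (For $n=1$ this group is trivial.) Let $W_n$ be the finite set of its elements of word length at most $L_n$, and put
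$$
Y_n=Y_{n-1}\times\T^{W_n}.
$$
Every $w\in W_n$ is $M_n$-bi-Lipschitz on $Y_{n-1}$. Hence, in $Y_{n-1}$,
\begin{equation}\label{sep}
d(wz_i,wz_j)\ge 4\rho_n\quad\text{whenever } i\ne j.
\end{equation}

For each $a\in A_1\sqcup\ldots\sqcup A_{n-1}$, the rule $w\mapsto aw$ is an injective partial map of $W_n$ to itself. Extend it to a permutation of $W_n$, and let $a$ act on $\T^{W_n}$ by moving the coordinates according to this permutation. We let $a$ act on $Y_n$ diagonally; it is still $K_{n-1}$-bi-Lipschitz.

Call a homeomorphism of $Y_n$ \emph{admissible} if it has the form
$$
(y,t)\mapsto\big(h(y),\,t+\phi(y)\big),
$$
where $h$ and $\phi=(\phi_w)_{w\in W_n}$ satisfy the following conditions.
\begin{enumerate}
\item[(A$_1$)] $h$ is a $2$-bi-Lipschitz homeomorphism of $Y_{n-1}$ that moves every point by at most $\eta_n$.
\item[(A$_2$)] Each $\phi_w\colon Y_{n-1}\to\T$ is $\Lambda_n$-Lipschitz.
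\item[(A$_3$)] $\sum_{i=0}^k\phi_w(wz_i)=0$ for every $w\in W_n$.
\end{enumerate}
Admissible maps are $K_n$-bi-Lipschitz. By the Arzel\`a--Ascoli theorem, there is a finite set $A_n$ of admissible maps such that every admissible map is within uniform distance $\eta_{n+1}$ of an element of $A_n$. This completes the inductive step.

\begin{lem}\label{move}
For $j=1,\ldots,k$, let $u_j=(y_j,t_j)$ and $u_j'=(y_j',t_j')$ be points of $Y_{n-1}\times\T^{W_n}$. Suppose that the points $y_j$ are at pairwise distances at least $2\rho_n$ and that $d(y_j,y_j')\le\eta_n$ for all $j$. Then there is $a\in A_n$ such that $d(au_j,u_j')\le\eta_{n+1}$ for all $j$.
\end{lem}

\begin{proof}
It suffices to find an admissible map that takes each $u_j$ to $u_j'$. For $y\in Y_{n-1}$, define a function on $Y_{n-1}$ by
$$
\psi_y(x)=\max\{0,\,1-d(x,y)/\rho_n\}.
$$
Choose real vectors $e_j$ of maximum norm at most $\eta_n$ such that $y_j+e_j=y_j'$, and let
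$$
h(x)=x+\sum_{j=1}^k\psi_{y_j}(x)e_j.
$$
At each point at most one of the functions $\psi_{y_j}$ is non-zero. Thus $h(y_j)=y_j'$ and $h$ moves every point by at most $\eta_n$. The sum on the right is Lipschitz with constant $k\eta_n/\rho_n\le 1/2$. Hence $h$ is $2$-bi-Lipschitz, and it is onto by the contraction principle. This proves (A$_1$).

Fix $w\in W_n$. Let $c_j\in[0,1)$ represent the $w$-th coordinate of $t_j'-t_j$, and let $f=\sum_jc_j\psi_{y_j}$. Then $0\le f\le 1$ and $f(y_j)=c_j$. By (\ref{sep}), each of the $k$ points $y_j$ is at distance less than $2\rho_n$ from at most one of the $k+1$ points $wz_i$. Therefore some $wz_s$ is at distance at least $2\rho_n$ from all $y_j$. Define
$$
\phi_w=f-\Big(\sum_{i=0}^kf(wz_i)\Big)\psi_{wz_s}\pmod 1.
$$
Then $\phi_w(y_j)=c_j$, and $\phi_w$ is Lipschitz with constant $(k+(k+1))/\rho_n=\Lambda_n$. Finally, (A$_3$) holds because $\psi_{wz_s}(wz_i)$ equals $1$ for $i=s$ and $0$ otherwise.
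\end{proof}

Let $\Gamma$ be the free group on $\bigsqcup_nA_n$ and let
$$
X=Y_0\times\prod_{n\ge 1}\T^{W_n}\cong\T^{\mathbb N}.
$$
A letter of level $n$ acts compatibly on all $Y_m$ with $m\ge n$, so $\Gamma$ acts on $X$ by homeomorphisms. We write $d_n(x,x')$ for the distance between the projections of $x,x'\in X$ to $Y_n$. These pseudometrics increase with $n$ and define the topology of $X$. For $w\in W_n$, we denote by $t_{n,w}(x)$ the $w$-th coordinate of $x$ in the factor $\T^{W_n}$. By construction, every letter $b$ of level less than $n$ satisfies
\begin{equation}\label{shift}
t_{n,bw}(bx)=t_{n,w}(x)\quad\text{whenever } w,bw\in W_n.
\end{equation}

\paragraph{3.3. The main estimate.}
The next lemma says that short words almost preserve the sums that appear in (A$_3$).

\begin{lem}\label{est}
Let $\omega$ be a word of length at most $L_n$ in letters of level at most $n$. Let $\bar\omega\in W_n$ be the element obtained from $\omega$ by deleting all letters of level $n$. Then
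\begin{enumerate}
\item[(a)] $d_{n-1}(\omega x,\bar\omega x)\le L_nM_n\eta_n$ for all $x\in X$;
\item[(b)] $\big|\sum_{i=0}^kt_{n,\bar\omega}(\omega z_i)\big|\le 1/8$.
\end{enumerate}
\end{lem}

\begin{proof}
Delete the letters of level $n$ one at a time, from left to right. Each step replaces a word $\alpha b\beta$ with $\alpha\beta$, where $b$ has level $n$ and $\alpha$ consists of at most $L_n$ letters of lower level. With respect to $d_{n-1}$, the letter $b$ moves points by at most $\eta_n$ and $\alpha$ is $M_n$-Lipschitz. Thus each step changes the image of $x$ by at most $M_n\eta_n$. This proves (a).

For a suffix $\beta$ of $\omega$, put
$$
S(\beta)=\sum_{i=0}^kt_{n,\bar\beta}(\beta z_i).
$$
For the empty suffix this sum is $0$. Let $b\beta$ be a suffix of $\omega$, where $b$ is a letter. If $b$ has level less than $n$, then $S(b\beta)=S(\beta)$ by (\ref{shift}).

Suppose now that $b=a^{\pm 1}$, where $a\in A_n$ is given by a pair $(h,\phi)$. Put $w=\bar\beta=\overline{b\beta}$. Then
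$$
S(b\beta)-S(\beta)=\pm\sum_{i=0}^k\phi_w(y_i),
$$
where $y_i\in Y_{n-1}$ is the projection of $\beta z_i$ if $b=a$, and of $b\beta z_i$ if $b=a^{-1}$. In both cases, part (a) gives $d(y_i,wz_i)\le L_nM_n\eta_n$. By (A$_2$) and (A$_3$),
$$
|S(b\beta)-S(\beta)|\le(k+1)\Lambda_nL_nM_n\eta_n.
$$
Adding up at most $L_n$ such terms and using (\ref{eta}), we obtain $|S(\omega)|\le 1/8$.
\end{proof}

\paragraph{3.4. The group topology.}
We topologize $\Gamma$ using a weighted variant of Graev's norm on a free group \cite{Gra}. For $g\in\Gamma$, let $\wt(g)$ be the total weight of the reduced word representing $g$, where letters of level $n$ have weight $\ell_n$. A \emph{factor of level $n$} is a word $gbg^{-1}$, where $g$ is a reduced word and $b$ is a letter of level $n$. Its \emph{cost} is
$$
\frac{1+\wt(g)}{\ell_n}.
$$
For $\gamma\in\Gamma$, let $\|\gamma\|$ be the infimum of the total costs of products of factors that represent $\gamma$. Then
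$$
\|\gamma^{-1}\|=\|\gamma\|,\qquad
\|\gamma\gamma'\|\le\|\gamma\|+\|\gamma'\|,\qquad
\|g\gamma g^{-1}\|\le(1+\wt(g))\|\gamma\|.
$$
Hence the sets $\{\gamma\mid\|\gamma\|<\varepsilon\}$ form a base of neighborhoods of $1$ for a group topology on $\Gamma$.

\begin{lem}\label{small}
Let $\gamma\in\Gamma$ and $n\ge 1$.
\begin{enumerate}
\item[(a)] If $\|\gamma\|<1/\ell_n$, then $d_n(\gamma x,x)\le 2^{-n}$ for all $x\in X$.
\item[(b)] If $\|\gamma\|<1$, then there is $w\in W_n$ such that $\big|\sum_{i=0}^kt_{n,w}(\gamma z_i)\big|\le 1/4$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\gamma$ as a product of factors of total cost less than $1$; in case (a), take the total cost to be less than $1/\ell_n$. For $m\ge 0$, let $\gamma_m$ be the word obtained by keeping only the factors of level at most $m$. Thus $\gamma_m$ represents $\gamma$ for all large $m$.

The sum of the numbers $1+\wt(g)$ over all factors $gbg^{-1}$ of level $m$ is less than $\ell_m$. This has two consequences. First, these factors have total length at most $2\ell_m$, so $\gamma_m$ has length at most $2(\ell_1+\cdots+\ell_m)\le L_m$. Second, their conjugators $g$ involve only letters of level less than $m$. Hence all letters of $\gamma_m$ have level at most $m$, and those of level $m$ are exactly the middle letters of the factors of level $m$. Deleting them leaves a word equal to $\gamma_{m-1}$ in $\Gamma$.

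By Lemma \ref{est}(a) and (\ref{eta}), for every $x\in X$ we have
\begin{equation}\label{tail}
d_n(\gamma x,\gamma_nx)\le\sum_{m>n}d_{m-1}(\gamma_mx,\gamma_{m-1}x)\le\sum_{m>n}\frac{2^{-m}}{8(k+1)}=\frac{2^{-n}}{8(k+1)}.
\end{equation}
In case (a) there are no factors of level at most $n$, so $\gamma_n=1$ and the claim follows. In case (b), let $w=\gamma_{n-1}\in W_n$. Lemma \ref{est}(b) gives $|\sum_it_{n,w}(\gamma_nz_i)|\le 1/8$. By (\ref{tail}), replacing $\gamma_n$ with $\gamma$ changes this sum by at most $1/8$.
\end{proof}

Let $\widehat\Gamma$ be the Hausdorff completion of $\Gamma$ with respect to the two-sided uniformity. Since $\Gamma$ is countable and first countable, $\widehat\Gamma$ is a Polish group. By Lemma \ref{small}(a), the homomorphism $\Gamma\to Homeo(X)$ is continuous, where $Homeo(X)$ has the topology of uniform convergence. The latter group is Polish and hence complete in its two-sided uniformity. Therefore the action of $\Gamma$ extends to a continuous action of $\widehat\Gamma$ on $X$.

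\paragraph{3.5. Proof of Theorem \ref{polish}.}
The quotient of $\widehat\Gamma$ by the kernel of this action is a Polish group acting faithfully and continuously with the same orbits on tuples. Thus it suffices to prove the following.

\begin{prop}
The action of $\widehat\Gamma$ on $X$ is $k$-transitive but not transitive on $(k+1)$-element subsets.
\end{prop}

\begin{proof}
We first show that all orbits on $X^{(k)}$ are open. Let $\bar x=(x_1,\ldots,x_k)\in X^{(k)}$. Since $\rho_m\to 0$, there is $n$ such that $d_{m-1}(x_i,x_j)\ge 4\rho_m$ for all $i\ne j$ and all $m\ge n$. Let $\bar x'=(x_1',\ldots,x_k')$ be any tuple with $d_{n-1}(x_j',x_j)\le\eta_n$ for all $j$. Put $g_{n-1}=1$. We choose $a_m\in A_m$ for $m\ge n$ so that the elements $g_m=a_mg_{m-1}$ satisfy
\begin{equation}\label{conv}
d_m(g_mx_j',x_j)\le\eta_{m+1}\quad\text{for all } j.
\end{equation}
Suppose that (\ref{conv}) holds with $m-1$ in place of $m$. Then the points $g_{m-1}x_j'$ are at pairwise $d_{m-1}$-distances at least $4\rho_m-2\eta_m\ge 2\rho_m$, and Lemma \ref{move} provides the required $a_m$.

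By (\ref{ell}), we have $\|g_mg_{m-1}^{-1}\|=\|a_m\|\le 2^{-m}$ and
$$
\|g_{m-1}^{-1}g_m\|=\|g_{m-1}^{-1}a_mg_{m-1}\|\le\frac{1+\ell_1+\cdots+\ell_{m-1}}{\ell_m}\le 2^{-m}.
$$
Thus $(g_m)$ is a Cauchy sequence in the two-sided uniformity. By (\ref{conv}), its limit in $\widehat\Gamma$ takes $\bar x'$ to $\bar x$. This shows that the orbit of $\bar x$ contains a neighborhood of $\bar x$.

Next, $X^{(k)}$ is path connected. Indeed, any two of its elements project to $Y_m^{(k)}$ for some $m$. The projections can be joined by a path in $Y_m^{(k)}$ since $Y_m$ is a connected manifold of dimension at least $2$, and the remaining coordinates can be joined by arbitrary paths. As all orbits are open, the action is $k$-transitive.

Finally, let $Z$ be the set of all $(x_0,\ldots,x_k)\in X^{k+1}$ such that for every $n\ge 1$ there is $w\in W_n$ with
$$
\Big|\sum_{i=0}^kt_{n,w}(x_i)\Big|\le\frac14.
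$$
This set is invariant under permutations of the entries, and it is closed since each $W_n$ is finite. Its interior is empty: for arbitrarily large $n$, we can make all sums at level $n$ equal to $1/2$ by changing only the component of $x_0$ in $\T^{W_n}$.

Let $B$ be the closure in $\widehat\Gamma$ of the image of $\{\gamma\in\Gamma\mid\|\gamma\|<1\}$. It is a neighborhood of $1$, so $\widehat\Gamma=\Gamma B$. Let $\bar z=(z_0,\ldots,z_k)$. By Lemma \ref{small}(b), $B\bar z\subseteq Z$. Therefore the orbit of $\bar z$ is contained in $\Gamma Z$, which is meagre and invariant under permutations of the entries. By the Baire category theorem, the non-empty open set $X^{(k+1)}$ contains a tuple outside $\Gamma Z$. The set of its entries is not in the orbit of $\{z_0,\ldots,z_k\}$.
\end{proof}

\section{Locally finite groups}

Fix a prime $p\ge 5$ and put $k=p-1$. As usual, a \emph{$p'$-group} is a finite group whose order is not divisible by $p$. The following lemma uses the standard embedding of an $H$-set into a coinduced one, on which a wreath product acts.

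\begin{lem}\label{step}
Let a $p'$-group $H$ act faithfully on a finite set $\Omega$ with $|\Omega|\ge k$. Then there is a $p'$-group $H'\ge H$ acting faithfully on a finite set $\Omega'\supsetneq\Omega$ such that the action of $H$ on $\Omega'$ extends the given one and $\Omega^{(k)}$ is contained in a single $H'$-orbit.
\end{lem}

\begin{proof}
By Dirichlet's theorem, there is a prime $q\ge|\Omega|$ that is a primitive root modulo $p$. Let $P=PGL_{k-1}(\F_q)$ and let $\Pi$ be the projective space of $\F_q^{k-1}$. Since $p$ divides neither $q$ nor any of the numbers $q^i-1$ with $1\le i\le p-2$, $P$ is a $p'$-group.

Choose an injection $\iota$ from $\Omega$ to the curve
$$
\{[1:t:\cdots:t^{k-2}]\mid t\in\F_q\}\subseteq\Pi.
$$
By the Vandermonde formula, any $k-1$ distinct points of this curve span $\Pi$. Thus any $k$ distinct points of the curve form a projective frame. The group $P$ is transitive on ordered frames.

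Let $\Omega'$ be the set of all functions $H\to\Pi$. The wreath product $H'=P^H\rtimes H$ is a $p'$-group and acts faithfully on $\Omega'$, where $P^H$ acts coordinatewise and $(hf)(u)=f(h^{-1}u)$ for $h\in H$. For $\omega\in\Omega$, define $f_\omega\in\Omega'$ by
$$
f_\omega(u)=\iota(u^{-1}\omega).
$$
The map $\omega\mapsto f_\omega$ is injective and $H$-equivariant, and it is not onto since $|\Pi|>q$. If $\omega_1,\ldots,\omega_k$ are distinct, then $(f_{\omega_1}(u),\ldots,f_{\omega_k}(u))$ is a frame for every $u\in H$. Hence all tuples $(f_{\omega_1},\ldots,f_{\omega_k})$ of this kind lie in one orbit of $P^H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lf}]
Start with the trivial group acting on a set of $k$ elements and apply Lemma \ref{step} repeatedly. The union $G$ of the resulting groups is countable and locally finite. It acts faithfully and $k$-transitively on the union of the resulting sets, which is infinite. Thus $G$ is infinite and $\td(G)\ge p-1$.

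If $G$ had a $p$-transitive action, some element of $G$ would permute $p$ points cyclically. Its order would then be divisible by $p$. This is impossible, since $G$ is a union of $p'$-groups.
\end{proof}

\section{Open questions}

The groups in Theorem \ref{lc} are not compactly generated, and the construction makes essential use of the growth of the sets $V_n$.

\begin{ques}
Let a compactly generated locally compact group act continuously and $4$-transitively on the Cantor set. Must the action be highly transitive?
\end{ques}

The proof of Theorem \ref{polish} requires infinitely many independent coordinates, and it gives no information about the closure of the group in $Homeo(\T^{\mathbb N})$.

\begin{ques}
Can a continuous action of a Polish group on a closed connected manifold have finite degree of transitivity $k\ge 4$?
\end{ques}

\begin{ques}\label{closed}
Is there a continuum $X$ and a closed subgroup of $Homeo(X)$ whose action has finite degree of transitivity $k\ge 4$?
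\end{ques}

A negative answer to Question \ref{closed} would imply that a continuum with $4$-transitive homeomorphism group is $n$-homogeneous for all $n$. A positive answer would be a natural first step towards a counterexample to the problem on $2$-homogeneous continua mentioned in the introduction.

\end{document}
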